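\documentclass[10pt]{amsart}

\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eup}{\mathrm{e}}
\newcommand{\iup}{\mathrm{i}}
\newcommand{\dup}{\mathrm{d}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Complex}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\cL}{\mathscr L}
\newcommand{\cH}{\mathscr H}
\newcommand{\cK}{\mathscr K}
\newcommand{\cG}{\mathscr G}
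\newcommand{\cE}{\mathscr E}
\newcommand{\cP}{\mathscr P}
\newcommand{\Mel}{\mathsf M}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title{Finite-field and complex constant term identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Macdonald's constant term identity evaluates the mean of a power of the Weyl
discriminant over a compact torus. In the early 1980s Evans began the search
for analogues in which the power is replaced by a multiplicative character of
a finite field. These have been found for the classical root systems and for
$\mathrm{G}_2$. We prove such an identity, uniformly, for every root system,
every finite field and every choice of characters, degenerate ones included.
We also prove the analogue over the field of complex numbers, a
Dotsenko--Fateev integral for arbitrary root systems.
\end{abstract}

\maketitle

\section{Constant terms and character sums}

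Random matrix theory led Dyson \cite{Dyson62} to the identity
\[
\CT\prod_{1\leq i\neq j\leq n}\Big(1-\frac{x_i}{x_j}\Big)^k=\frac{(kn)!}{(k!)^n},
\]
which Macdonald \cite{Macdonald82} later recognised as a statement about the
root system $\mathrm{A}_{n-1}$. Let $\Phi$ be a reduced root system of rank
$r$, with Weyl group $W$, weight lattice $P$ and simple roots $\alpha_i$,
$i\in I$. Let $k_{\alpha}$ be nonnegative integers, constant on $W$-orbits.
For a positive root with $\alpha^{\vee}=\sum_i c_i\alpha_i^{\vee}$ put
$h_{\alpha}=\sum_i c_ik_{\alpha_i}$. Macdonald conjectured, and Opdam
\cite{Opdam89} proved, that
\begin{equation}\label{Eq_Macdonald}
\CT\prod_{\alpha\in\Phi}(1-\eup^{\alpha})^{k_{\alpha}}
=\prod_{\alpha>0}\frac{(h_{\alpha}+k_{\alpha})!\,(h_{\alpha}-k_{\alpha})!}
{(h_{\alpha}!)^2}.
\end{equation}
If all $k_{\alpha}$ are equal to $k$, the product is $\prod_i\binom{d_ik}{k}$,
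where $d_1,\dots,d_r$ are the degrees of $W$.

Chappell, Lascoux, Warnaar and Zudilin \cite{CLWZ13} asked what becomes of such
constant terms when the exponents are complex. They settled the cases
$\mathrm{A}_2$ and $\mathrm{G}_2$ with the help of Dixon's sum, stated
conjectures for classical root systems, and obtained logarithmic identities by
differentiating at half-integral $k$. A complex power is a multiplicative
character, and this suggests a wider question: may the powers in
\eqref{Eq_Macdonald} be replaced by characters of other fields?

For classical root systems \eqref{Eq_Macdonald} is a form of the Selberg
integral, and much is known, see \cite{FW08}. Over $\Complex$ there is the
integral of Dotsenko--Fateev \cite{DF85} and Aomoto \cite{Aomoto87}. Over
finite fields there is the Selberg character sum, conjectured by Evans
\cite{Evans81} and evaluated by Anderson \cite{Anderson90} and Evans
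\cite{Evans91}. In 1983 Evans \cite{Evans83} proposed character sum analogues
of Macdonald's identities. He proved one for $\mathrm{G}_2$ in \cite{Evans92},
again using Dixon's sum, and raised the problem of the remaining root systems.
Denef and Loeser \cite{DL98} treated the Gaussian limit of
\eqref{Eq_Macdonald}, the Macdonald--Mehta integral, in characteristic prime to
$\abs{W}$. To our knowledge no analogue of \eqref{Eq_Macdonald} itself is known
for $\mathrm{F}_4$, $\mathrm{E}_6$, $\mathrm{E}_7$ or $\mathrm{E}_8$.
This leaves three questions.
\begin{enumerate}
\item Does every root system have a constant term identity over $\F_q$?
\item What happens in small characteristic, and for degenerate characters?
\item Does every root system have a Dotsenko--Fateev integral?
\end{enumerate}
We answer all three.

\medskip

Let $q$ be a power of any prime $p$, and let $T=\Spec\Z[P]$. For $w\in W$ let
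\[
T_w=\{t\in T(\overline{\F}_q):~t^q=wt\},
\]
a group of order $\det(q-w)$. For a function $F$ on $T(\overline{\F}_q)$ we
define
\[
\CT_q F=\frac{1}{\abs{W}}\sum_{w\in W}\det(-w)\sum_{t\in T_w}F(t).
\]
The name is justified by the fact that $\CT_q 1=1$, while
$\CT_q\eup^{\lambda}=0$ for fixed $\lambda\neq0$ and large $q$.

Let $\chi_{\alpha}$ be characters of $\F_q^{\times}$, constant on $W$-orbits of
roots. All characters, including the trivial one, are taken to vanish at $0$.
For an orbit $O\subseteq\Phi$ with character $\chi_O$, the Laurent polynomial
$D_O=\prod_{\alpha\in O}(1-\eup^{\alpha})$ maps each $T_w$ into $\F_q$. The
analogue of Macdonald's kernel is
\[
D^{\chi}=\prod_O\chi_O(D_O).
\]
The role of $h_{\alpha}$ is taken by
$\eta_{\alpha}=\prod_i\chi_{\alpha_i}^{c_i}$, and that of the factorial by the
Gauss sum
\[
g(\chi)=-\sum_{x\in\F_q^{\times}}\chi(x)\psi(x),\qquad g(1)=1.
\]
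Here $\psi$ is a nontrivial additive character, on which none of our formulas
depends.

\begin{theorem}[\textbf{Finite-field Macdonald constant term identity}]
\label{Thm_main}
If $\eta_{\alpha}\chi_{\alpha}\neq1$ for all $\alpha>0$, then
\[
\CT_q D^{\chi}=q^r\prod_{\alpha>0}
\frac{g(\eta_{\alpha}\chi_{\alpha})\,g(\eta_{\alpha}\chi_{\alpha}^{-1})}
{g(\eta_{\alpha})^2}.
\]
In particular, if the order of $\chi$ exceeds all of the degrees $d_i$, then
\[
\CT_q\,\chi\Big(\prod_{\alpha\in\Phi}(1-\eup^{\alpha})\Big)
=q^r\prod_{i=1}^r\frac{g(\chi^{d_i})}{g(\chi)\,g(\chi^{d_i-1})}.
\]
\end{theorem}

For the excluded characters further terms may appear, and these too are
explicit. For $J\subseteq I$ let $\Phi_J$ be the parabolic subsystem with simple
roots $\alpha_j$, $j\in J$, let $W_J$ be its Weyl group, and put
\[
G_J=q^{\abs{J}}\prod_{\alpha\in\Phi_J^+}
\frac{g(\eta_{\alpha}\chi_{\alpha})\,g(\eta_{\alpha}\chi_{\alpha}^{-1})}
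{g(\eta_{\alpha})^2},
\qquad
\epsilon_J=\prod_{\alpha\in\Phi^+\setminus\Phi_J}\chi_{\alpha}(-1).
\]
We call $J$ \emph{resonant} if
\[
\prod_{\alpha\in\Phi^+\setminus\Phi_J}
\chi_{\alpha}^{(\alpha,\alpha_i^{\vee})}=1\qquad\text{for all $i\in I$}.
\]
The set $I$ is always resonant.

\begin{theorem}[\textbf{Finite-field Macdonald constant term identity, all
characters}]\label{Thm_all}
For every reduced root system, every prime power $q$ and all $\chi_{\alpha}$,
\begin{equation}\label{Eq_all}
\CT_q D^{\chi}=\sum_{J\textup{ resonant}}(1-q)^{r-\abs{J}}\,\epsilon_J\,G_J.
\end{equation}
\end{theorem}

The half-integral exponents of \cite{CLWZ13} correspond to the quadratic
character. For this character \eqref{Eq_all} counts the regular semisimple
classes of a finite group of Lie type, see Corollary~\ref{Cor_rs}.

For the third question, let $x_1,\dots,x_r$ be the coordinates on $T$ given by
the fundamental weights, and let $\gamma(s)=\Gamma(1+s)/\Gamma(-s)$. A prime on
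a product means that the factor with argument $h_{\alpha}-k_{\alpha}$ is omitted
when $\alpha$ is simple.

\begin{theorem}[\textbf{Dotsenko--Fateev integral for root systems}]
\label{Thm_complex}
For complex $k_{\alpha}$ whose real parts are negative and sufficiently close
to $0$,
\begin{equation}\label{Eq_complex}
\int_{T(\Complex)}\prod_{\alpha\in\Phi}\abs{1-\eup^{\alpha}}^{2k_{\alpha}}
\prod_{i=1}^r\frac{\dup^2x_i}{\pi\abs{x_i}^2}
=\frac{1}{\abs{W}}\sideset{}{'}\prod_{\alpha>0}
\frac{\gamma(h_{\alpha}+k_{\alpha})\,\gamma(h_{\alpha}-k_{\alpha})}
{\gamma(h_{\alpha})^2}.
\end{equation}
\end{theorem}

Our proofs take \eqref{Eq_Macdonald} as an input and do not use the
classification of root systems. The interpretation of Selberg-type sums through
one-dimensional cohomology groups comes from Denef and Loeser
\cite{DL94,DL98}. The principle that such groups give products of Gauss sums is
due to Katz \cite{Katz90} and Gabber and Loeser \cite{GL96}, and its counterpart
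for gamma functions to Loeser and Sabbah \cite{LS91}. We add a positivity
argument which covers degenerate characters, and a vanishing cycle argument
which covers bad primes.

\medskip

Section~\ref{Sec_prelim} translates the sums into cohomology. In
Section~\ref{Sec_alcove} we compute this cohomology over $\Complex$, and in
Section~\ref{Sec_hyper} we determine the action of Frobenius on it.
Theorems~\ref{Thm_main} and~\ref{Thm_all} are proved in Section~\ref{Sec_proof}
and Theorem~\ref{Thm_complex} in Section~\ref{Sec_complex}.
Section~\ref{Sec_other} says what remains open.

\section{Preliminaries on root systems and character sums}\label{Sec_prelim}

We do not assume $\Phi$ to be irreducible. Let $E$ be the Euclidean space it
spans and $Q^{\vee}\subset E$ the coroot lattice. Let $U\subset T$ be the open
subscheme on which all $1-\eup^{\alpha}$ are invertible.

Fix a positive integer $N$ and \emph{positive} integers $a_{\alpha}$, constant
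on $W$-orbits. For $J\subseteq I$ define
\[
\lambda_J=\sum_{\alpha\in\Phi^+\setminus\Phi_J}a_{\alpha}\alpha,\qquad
f_J=\prod_{\alpha\in\Phi_J}(1-\eup^{\alpha})^{a_{\alpha}}
\prod_{\alpha\in\Phi^+\setminus\Phi_J}(-\eup^{\alpha})^{a_{\alpha}},
\qquad f=f_I.
\]
Both $\lambda_J$ and $f_J$ are $W_J$-invariant. For $L\subseteq J$,
\begin{equation}\label{Eq_initial}
f_J=f_L\prod_{\alpha\in\Phi_J^+\setminus\Phi_L}(1-\eup^{-\alpha})^{2a_{\alpha}}.
\end{equation}

Let $K=\Q(\mu_N)$. For a prime $\mathfrak p\nmid N$ of $K$, with residue field
$\F_q$, let $\omega$ be the $N$th power residue character of $\F_q^{\times}$ and
put $\chi_{\alpha}=\omega^{a_{\alpha}}$. Then $D^{\chi}=\omega(f)$, and
\[
\text{$J$ is resonant}\iff\lambda_J\in NP.
\]
This condition does not depend on $\mathfrak p$. Every case of
Theorem~\ref{Thm_all} arises in this way, for instance with $N=q-1$. We may
therefore fix $N$ and the $a_{\alpha}$, and prove \eqref{Eq_all} for all
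$\mathfrak p\nmid N$. Choose an auxiliary prime $\ell$ and identify $\Ql$ with
$\Complex$. Since $\ell$ is arbitrary, it suffices to treat
$\mathfrak p\nmid N\ell$.

Let $\cL$ be the Kummer sheaf on $\Gm$ over $\Z[\mu_N,1/N\ell]$ whose trace
function at each $\mathfrak p$ is $\omega$, see \cite{SGA4h}. Over $\Complex$ it
is a local system of rank one whose monodromy $\zeta$ is a primitive $N$th root
of unity. For a Laurent polynomial $u$ we write $\cL(u)$ for $u^*\cL$, extended
by zero across $u=0$ to a sheaf on $T$.

Cohomology is always taken after extending the ground field to its algebraic
closure. A superscript ${}^-$ denotes the part on which the Weyl group in
question acts by the sign character; for $\cL(f_J)$ this group is $W_J$. Over
$\F_q$ we write $[V]$ for the alternating trace of geometric Frobenius on a
graded space $V$. Grothendieck's trace formula, applied to Frobenius twisted by
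each $w\in W$, gives
\begin{equation}\label{Eq_trace}
\CT_q D^{\chi}=(-1)^r\big[H_c^*(T,\cL(f))^-\big].
\end{equation}
We use generic base change \cite{SGA4h} without further comment: each of our
cohomology groups over $K$ agrees with the corresponding group over $\F_q$,
compatibly with Frobenius, for all but finitely many $\mathfrak p$.

\section{The alcove}\label{Sec_alcove}

In this section we work over $\Complex$. Write $T(\Complex)=T_c\times E$, where
$T_c=E/Q^{\vee}$ is the compact torus and $\eup^{\lambda}$ takes the value
$\eup^{2\pi(\lambda,\xi+\iup\theta)}$ at the point $(\theta,\xi)$. Let $\dup t$
be the invariant holomorphic $r$-form with $\int_{T_c}\dup t=1$. Both $\dup t$
and the orientation of $T_c$ transform under $W$ by the sign character. Since
$f>0$ on $T_c\cap U$, the sheaf $\cL(f)$ is trivial there.

\begin{lemma}\label{Lem_alcove}
\textup{(1)} The total dimension of $H^*(T,\cL(f_J))^-$ is $2^{r-\abs{J}}$ if
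$J$ is resonant, and $0$ otherwise. For $J=I$ this space lies in degree $r$, and
integration over $T_c$ maps it isomorphically to $\Complex$.

\textup{(2)} If $I$ is the only resonant set, then $H_c^*(T,\cL(f))^-$ is
one-dimensional and lies in degree $r$.
\end{lemma}

\begin{proof}
(1) Scaling $\xi$ by positive reals preserves the zero set of $f_J$, so
$\cL(f_J)$ is locally constant on the orbits of this action. Its cohomology is
therefore that of its restriction to $T_c$, see \cite[Section 3.7]{KS90}.

Let $B_J$ be the quotient of $\{t\in T_c:f_J(t)\neq0\}$ by $W_J$. This is also
the quotient by $Q^{\vee}\rtimes W_J$ of the complement in $E$ of the hyperplanes
$(\alpha,\theta)\in\Z$, $\alpha\in\Phi_J$. The normal subgroup
$Q_J^{\vee}\rtimes W_J$ permutes the components of this complement simply
transitively. Hence $B_J$ is the quotient of one component, an open convex set,
by a group isomorphic to
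\[
\Omega_J=Q^{\vee}/Q_J^{\vee}\cong\Z^{r-\abs{J}}.
\]
Since $\Omega_J$ is torsion-free, it acts freely. So $W_J$ acts freely too, and
$B_J$ is an aspherical manifold with fundamental group $\Omega_J$, whose
orientation sheaf is given by the sign character. By Poincar\'e duality,
\[
H^i(T_c,\cL(f_J))^-\cong H_{r-i}(B_J,\cL(f_J)).
\]
Away from its zeros on $T_c$, the function $f_J$ is $\pm\eup^{\lambda_J}$ times
a positive function. The right-hand side is thus the homology of $\Omega_J$ with
coefficients in the character $\mu\mapsto\zeta^{(\lambda_J,\mu)}$. This homology
vanishes unless the character is trivial, that is, unless $J$ is resonant, and
then it has dimension $2^{r-\abs{J}}$. For $J=I$ the space $B_J$ is the open
alcove, which gives the last assertion.

(2) Consider the proper map $T(\Complex)\to E/W$. Let $\xi$ be dominant with
stabiliser $W_J$. On $T_c\times\{\xi\}$ we have $\abs{\eup^{-\alpha}}<1$ for
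$\alpha\in\Phi^+\setminus\Phi_J$, so by \eqref{Eq_initial} the function $f/f_J$
has a $W_J$-invariant logarithm there. The stalk at $\xi$ of the sign part of
the direct image of $\cL(f)$ is therefore $H^*(T_c,\cL(f_J))^-$. By (1) it
vanishes for $\xi\neq0$, and is one-dimensional in degree $r$ for $\xi=0$.
\end{proof}

The proof also recovers the well-known fact that $W$ acts freely on
$U(\Complex)$.

The next lemma says that the alcove cannot be pushed into the region where $f$
is small. It requires no assumption on $\zeta$. Let
$U_{\varepsilon}=\{t\in U(\Complex):\abs{f(t)}<\varepsilon\}$.

\begin{lemma}\label{Lem_positive}
For $0<\varepsilon<\max_{T_c}f$, the natural map
\[
H^r(U,U_{\varepsilon};f^*\cL)^-\longrightarrow H^r(T,\cL(f))^-
\]
is surjective.
\end{lemma}

\begin{proof}
Choose a regular value $\varepsilon'\in(0,\varepsilon)$ of $f|_{T_c}$ and let
$\Xi=\{t\in T_c:f(t)\geq\varepsilon'\}$. This is a relative cycle of
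$(U,U_{\varepsilon})$ with coefficients in the dual of $f^*\cL$. Chains with
these coefficients pair with the closed multivalued forms $f^s\,\dup t$, for $s$
in a fixed coset of $\Z$ in $\Q$.

Suppose that $\Xi$ is zero in relative homology. Then it differs by a boundary
in $U$ from a finite smooth chain $c$ in $U_{\varepsilon}$. By Stokes' theorem,
\[
\int_{\Xi}f^s\,\dup t=\int_c f^s\,\dup t=O(\varepsilon^s)
\qquad(s\to+\infty).
\]
This is impossible, since the integrand on the left is positive and
$f>\varepsilon$ on an open part of $\Xi$.

Hence some class in $H^r(U,U_{\varepsilon};f^*\cL)$ pairs nontrivially with
$\Xi$, and so does its sign component. This pairing is the integral over $T_c$
of the image of the class in $H^r(T,\cL(f))$. Now apply
Lemma~\ref{Lem_alcove}(1).
\end{proof}

\section{The hypergeometric constituent}\label{Sec_hyper}

By Lemma~\ref{Lem_alcove}, $H^r(T,\cL(f))^-$ is a one-dimensional representation
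of $\Gal(\overline{K}/K)$. We now identify it.

\begin{proposition}\label{Prop_Frobenius}
For all but finitely many $\mathfrak p$, Frobenius acts on $H^r(T,\cL(f))^-$ by
$G_I$.
\end{proposition}

For a constructible complex $\cP$ on $\Gm$ and the inclusion
$j:\Gm\to\mathbb A^1$, put
\[
\Mel(\cP)=R\Gamma(\mathbb A^1,j_!\cP).
\]
We need the following facts from \cite[Chapter 8]{Katz90} and
\cite[Chapters 2 and 3]{Katz12}; see also \cite{GL96}.

\begin{itemize}
\item[(K1)] If $\cP$ is perverse, then $\Mel(\cP)$ lies in degree $0$, and its
dimension is the Euler characteristic $e(\cP)=e(\cP\otimes\cL)$. The simple
perverse sheaves with $e=0$ are the shifted tame local systems of rank one on
$\Gm$. We call these \emph{negligible}.

\item[(K2)] Over $\overline{\F}_p$, the simple perverse sheaves with $e=1$ form
a group under middle convolution. It is the product of the group of point
masses $\delta_C$, $C\in\overline{\F}_p^{\times}$, and the free abelian group on
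the sheaves $\cE_{\vartheta}=\cL_{\psi}\otimes\cL_{\vartheta}[1]$. Here
$\cL_{\psi}$ is the Artin--Schreier sheaf and $\vartheta$ runs over the tame
characters. The tame elements other than point masses are the products
\[
\delta_C\prod_{i=1}^d\cE_{\vartheta_i}\cE_{\vartheta_i'}^{-1},
\qquad d\geq1,\quad \vartheta_i\neq\vartheta_{i'}'\text{ for all $i,i'$}.
\]
Such a sheaf is singular in $\Gm$ only at $C$, and its local monodromy has the
characters $\vartheta_i$ at $0$ and $\vartheta_i'$ at $\infty$.

\item[(K3)] For $p\nmid m$, the direct image $\cG_m$ of $\cL_{\psi}[1]$ under
$x\mapsto x^m$ is geometrically isomorphic to
$\delta_{m^m}\prod_{\vartheta^m=1}\cE_{\vartheta}$.

\item[(K4)] The functor $\cP\mapsto\Mel(\cP\otimes\cL)$ takes middle convolution
to tensor product, compatibly with Frobenius.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{Prop_Frobenius}]
We may assume that $r\geq1$. View $f$ as a map $U\to\Gm$ over $\Q$ and let
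\[
\cK=(Rf_*\Ql)^-[r].
\]

\smallskip
\emph{Step 1. The complex $\cK$ has exactly one non-negligible constituent.}
Let $\cL'$ be a Kummer sheaf of sufficiently large order. Since $\lambda_J\neq0$
for $J\neq I$, only $I$ is resonant for $\cL'$ and its dual. By
Lemma~\ref{Lem_alcove}(2) and Poincar\'e duality,
\[
H^*(\Gm,\cK\otimes\cL')=H^{*+r}(U,f^*\cL')^-
\]
is one-dimensional and lies in degree $0$. The local monodromy of
$\cK\otimes\cL'$ at $0$ has no eigenvalue $1$, so this space equals
$\Mel(\cK\otimes\cL')$. By (K1), the perverse cohomology sheaves of $\cK$
together have exactly one non-negligible geometric constituent $\cH$. It occurs
in degree $0$ and has $e(\cH)=1$. Being unique, it is a subquotient defined over
$\Q$.

\smallskip
\emph{Step 2. There is a Galois-equivariant isomorphism}
\begin{equation}\label{Eq_iso}
\Mel(\cH\otimes\cL)\cong H^r(T,\cL(f))^-.
\end{equation}
By Step 1 and (K1), the left-hand side is one-dimensional and equal to
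$\Mel(\cK\otimes\cL)$. Let $\bar f:T\to\mathbb A^1$ be the extension of $f$. The
adjunction map $j_!Rf_*f^*\cL\to R\bar f_*\cL(f)$ gives a map from the left-hand
side to the right-hand side. Over $\Complex$, the group
$H^r(U,U_{\varepsilon};f^*\cL)$ is the cohomology of $j_!Rf_*f^*\cL$ with
supports in $\{\abs{x}\geq\varepsilon\}$. Thus the surjection of
Lemma~\ref{Lem_positive} factors through our map, which must be an isomorphism.

\smallskip
\emph{Step 3. The monodromy of $\cH$.}
Apply \eqref{Eq_Macdonald} with $k_{\alpha}=ka_{\alpha}$. This gives
\begin{equation}\label{Eq_ratio}
\CT f^k=\frac{\prod_u(m_uk)!}{\prod_v(n_vk)!}\qquad(k\geq0),
\end{equation}
where, with $h_{\alpha}$ formed from the $a_{\alpha}$, the $m_u$ are the nonzero
numbers among the $h_{\alpha}\pm a_{\alpha}$, and the $n_v$ are the
$h_{\alpha}$, each taken twice. These are positive integers with
$\sum m_u=\sum n_v$. There are $r$ more $n_v$ than $m_u$, because
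$h_{\alpha}=a_{\alpha}$ exactly when $\alpha$ is simple.

Remove the common elements from the multisets $\{i/m_u:1\leq i\leq m_u\}$ and
$\{i/n_v:1\leq i\leq n_v\}$. This leaves disjoint multisets $b_1,\dots,b_d$ and
$b_1',\dots,b_d'$ in $(0,1]$, the second of which contains $1$. With
$C=\prod m_u^{m_u}/\prod n_v^{n_v}$ we find that, for large $x$,
\[
F(x):=\int_{T_c}\frac{\dup t}{1-f(t)/x}
=\sum_{k\geq0}\frac{(b_1)_k\cdots(b_d)_k}{(b_1')_k\cdots(b_d')_k}
\Big(\frac{C}{x}\Big)^k
\]
is a ${}_dF_{d-1}$ series. By \cite[Sections 2 and 3]{BH89}, its branches span
an irreducible local system $\mathscr V$ of rank $d$ on $\Gm\setminus\{C\}$. The
monodromy of $\mathscr V$ at $C$ is a pseudo-reflection, and its eigenvalues at
$0$ and $\infty$ are the $\eup^{2\pi\iup b_i}$ and the $\eup^{2\pi\iup b_i'}$
respectively. Both multisets of eigenvalues are stable under inversion, so the
same description applies to the dual of $\mathscr V$.

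For large $x$, the torus $T_c$ defines a class in
$H_r(T\setminus f^{-1}(x))^-$, and $F(x)$ is a period of this class. Hence, over
a dense open subset of $\Gm$, the local system $\mathscr V$ is a subquotient of
the one formed by these homology groups. In the Gysin sequence
\[
H_{r-1}(f^{-1}(x))^-\longrightarrow H_r(T\setminus f^{-1}(x))^-
\longrightarrow H_r(T)
\]
the last term is constant. So the dual of $\mathscr V$ is generically a
subquotient of $(R^{r-1}f_*\Ql)^-$. Its middle extension is singular at $C$ and
hence not negligible. By Step 1, it is $\cH$.

\smallskip
\emph{Step 4. Reduction modulo $p$.}
For all large $p$, the sheaf $\cH$ has a reduction $\cH_p$ over $\F_p$. By
Grothendieck's specialisation theorem, $\cH_p$ is tame and geometrically simple,
with the same local monodromy as $\cH$. By (K2) and (K3) it is geometrically
isomorphic to $\prod_u\cG_{m_u}\prod_v\cG_{n_v}^{-1}$. Over $\F_p$ the two
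sheaves therefore differ by a constant twist, say by $c_p\in\Ql^{\times}$.

Over $\F_q$, Frobenius acts on $\Mel(\cG_m\otimes\cL)$ by $g(\omega^m)$. From
(K4) and \eqref{Eq_iso} we see that for almost all $\mathfrak p$ it acts on
$H^r(T,\cL(f))^-$ by
\begin{equation}\label{Eq_cp}
c_p^{[\F_q:\F_p]}\;\frac{\prod_u g(\omega^{m_u})}{\prod_v g(\omega^{n_v})}.
\end{equation}
The constant $c_p$ does not depend on $N$, so we may compute it with $N=1$. Then
\eqref{Eq_cp} is just $c_p$. On the other hand, for $N=1$ the map
$H^r(T,\cL(f))^-\to H^r(T)=\Ql(-r)$ is an isomorphism, by
Lemma~\ref{Lem_alcove}(1). Hence $c_p=p^r$ for large $p$, and \eqref{Eq_cp} is
equal to $G_I$.
\end{proof}

\section{The finite-field Macdonald constant term identity}\label{Sec_proof}

We first prove \eqref{Eq_all} for almost all $\mathfrak p$, then remove the
exceptions, and finally draw the consequences.

\subsection{Large characteristic}

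The trace formula \eqref{Eq_trace} involves compactly supported cohomology,
whereas Proposition~\ref{Prop_Frobenius} concerns ordinary cohomology. The next
lemma relates the two.

\begin{lemma}\label{Lem_boundary}
For $J\subseteq I$ and $\mathfrak p\nmid N\ell$,
\[
\big[H^*(T,\cL(f_J))^-\big]
=\sum_{L\subseteq J}(-1)^{r-\abs{L}}\big[H_c^*(T,\cL(f_L))^-\big].
\]
\end{lemma}

\begin{proof}
Let $b:T\to\overline{T}$ be the toric compactification given by the fan of Weyl
chambers of $\Phi$. We label its orbits $O_{\sigma}$ by relatively open cones
$\sigma$, in such a way that $\eup^{-\alpha}$ vanishes on $O_{\sigma}$ when
$\alpha$ is positive on $\sigma$. Then $O_{\sigma}=T/T_{\sigma}$, where the
cocharacters of the subtorus $T_{\sigma}$ span the same space as $\sigma$. Let
$\pi_{\sigma}:T\to O_{\sigma}$ be the projection.

The cones in the closed dominant chamber of $\Phi_J$ represent the $W_J$-orbits
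of cones. Such a cone $\sigma$ has stabiliser $W_L$, where
$L=\{i\in J:\alpha_i|_{\sigma}=0\}$, and $W_L$ acts trivially on $T_{\sigma}$.
Since $\overline{T}$ is proper, the left-hand side of the lemma is
\[
\sum_{\sigma}\big[H_c^*(O_{\sigma},Rb_*\cL(f_J))^-\big],
\]
summed over these representatives, with sign parts taken for $W_L$.

By \eqref{Eq_initial}, $f_J/f_L$ is a $W_L$-invariant unit near $O_{\sigma}$,
equal to $1$ on $O_{\sigma}$. By the projection formula we may thus replace
$f_J$ by $f_L$ in the summand. Translation by $T_{\sigma}$ multiplies $f_L$ by
the character $\eup^{\lambda_L}$. A suitable cocharacter of $T_{\sigma}$,
divisible by $N$, therefore preserves $\cL(f_L)$ and contracts the affine chart
of $\sigma$ onto $O_{\sigma}$. By the contraction principle,
\[
Rb_*\cL(f_L)\big|_{O_{\sigma}}=R\pi_{\sigma*}\cL(f_L).
\]
If $\cL(\eup^{\lambda_L})$ is nontrivial on $T_{\sigma}$, then this complex and
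$R\pi_{\sigma!}\cL(f_L)$ both vanish. Otherwise
$\cL(f_L)=\pi_{\sigma}^*\mathscr F$ for a sheaf $\mathscr F$ on $O_{\sigma}$, and
the two complexes have cohomology sheaves $\mathscr F\otimes H^*(T_{\sigma})$ and
$\mathscr F\otimes H_c^*(T_{\sigma})$. Here
$[H^*(T_{\sigma})]=(1-q)^{\dim\sigma}$ and
$[H_c^*(T_{\sigma})]=(q-1)^{\dim\sigma}$. In either case the summand equals
\[
(-1)^{\dim\sigma}\big[H_c^*(T,\cL(f_L))^-\big].
\]
The cones with a given $L$ partition a relatively open convex set of dimension
$r-\abs{L}$, so their signs add up to $(-1)^{r-\abs{L}}$.
\end{proof}

\begin{proof}[Proof of \eqref{Eq_all} for almost all $\mathfrak p$]
M\"obius inversion of Lemma~\ref{Lem_boundary}, together with \eqref{Eq_trace},
gives
\begin{equation}\label{Eq_inverted}
\CT_q D^{\chi}=\sum_{J\subseteq I}(-1)^{\abs{J}}\big[H^*(T,\cL(f_J))^-\big].
\end{equation}
For almost all $\mathfrak p$ the terms on the right may be computed over $K$. By
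Lemma~\ref{Lem_alcove}(1), only resonant $J$ contribute.

Let $J$ be resonant. Then $\eup^{\lambda_J}$ is the $N$th power of a
$W_J$-invariant character of $T$. Hence $\cL(f_J)$ is the constant twist by
$\epsilon_J$ of $\cL(f^J)$, where
$f^J=\prod_{\alpha\in\Phi_J}(1-\eup^{\alpha})^{a_{\alpha}}$. Let $T^J\subset T$
be the subtorus with cocharacter lattice $Q_J^{\vee}$, and let $Z$ be the
identity component of the common kernel of the roots in $\Phi_J$. Pullback along
the isogeny $T^J\times Z\to T$ is an injection
\[
H^*(T,\cL(f^J))^-\longrightarrow H^*(T^J,\cL(f^J))^-\otimes H^*(Z).
\]
By Lemma~\ref{Lem_alcove}(1) for $\Phi$ and for $\Phi_J$, both sides have
dimension $2^{r-\abs{J}}$, so this is an isomorphism.
Proposition~\ref{Prop_Frobenius} for the root system $\Phi_J$ now yields
\[
\big[H^*(T,\cL(f_J))^-\big]=\epsilon_J\,(-1)^{\abs{J}}G_J\,(1-q)^{r-\abs{J}}.
\]
Substituting this into \eqref{Eq_inverted} gives \eqref{Eq_all}.
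\end{proof}

\subsection{Arbitrary characteristic}

At small primes the strata of the arrangement $\{\eup^{\alpha}=1\}$ collide, and
the cohomology of $U$ changes. Its sign part, however, does not.

\begin{proposition}\label{Prop_special}
For every $\mathfrak p\nmid N\ell$, the specialisation map
\[
H_c^*(U_{\overline{\F}_q},f^*\cL)^-\longrightarrow
H_c^*(U_{\overline{K}},f^*\cL)^-
\]
is an isomorphism.
\end{proposition}

We use two general results on schemes of finite type over the ring of integers
of a $p$-adic field.
\begin{itemize}
\item[(G)] (Gabber, see \cite[Section 4]{Illusie94} and
\cite[Section 2]{Illusie03}.) Extension by zero along an affine open immersion
preserves perversity, and so does the vanishing cycle functor, up to a shift.
\item[(Z)] (Zheng \cite{Zheng09}.) Systems of $\ell$-adic complexes,
$\ell\neq p$, which are equivariant under a finite group and have traces
independent of $\ell$, retain this property under the six operations and nearby
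cycles.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{Prop_special}]
We work over the ring of integers of $K_{\mathfrak p}$. Refine the Weyl fan to
obtain a smooth projective $W$-equivariant toric compactification
$b:T\to\overline{T}$. Let $\iota:U\to\overline{T}$ be the inclusion, which is
affine, and let $\pi:\overline{T}\to Y=\overline{T}/W$ be the finite quotient
map. Put
\[
\mathscr S(\cL)=(\pi_*\iota_!f^*\cL)^-.
\]
Since $Y$ is proper, it suffices to show that the complex $V(\cL)$ of vanishing
cycles of $\mathscr S(\cL)$ is zero.

First replace $\cL$ by the constant sheaf. A geometric point of $T$ with
$\eup^{\alpha}=1$ is fixed by the reflection in $\alpha$, so it does not
contribute to sign parts. Therefore $\mathscr S(\Ql)=(\pi_*b_!\Ql)^-$. The
boundary of $\overline{T}$ is a relative normal crossings divisor, so $b_!\Ql$
has no vanishing cycles \cite[XIII, 2.1.11]{SGA7}. Thus $V(\Ql)=0$.

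By (G), $V(\cL)$ is perverse up to a shift. A nonzero perverse sheaf has nonzero
Euler characteristic at a general closed point of its support. So it is enough
to show that $V(\cL)$ and $V(\Ql)$ have the same Euler characteristic at each
point $y\in Y(\overline{\F}_q)$. The stalks of $\mathscr S(\cL)$ and
$\mathscr S(\Ql)$ at $y$ have equal dimension, and it remains to compare their
nearby cycles.

For this we adapt an argument of Deligne and Lusztig \cite[Section 3]{DL76}.
Let $\nu:\tilde U\to U$ be the covering $z^N=f$. The group $H=W\times\mu_N$ acts
freely on the generic fibre of $\tilde U$. On the generic fibre of $Y$, the
stalks of $\pi_*\iota_!\nu_*\Z_{\ell}$ are thus free $\Z_{\ell}[H]$-modules.
Consequently the stalk $R_{\ell}$ at $y$ of its nearby cycles is a perfect
complex of $\Z_{\ell}[H]$-modules. Every element of $H$ whose order is divisible
by $\ell$ therefore has trace zero on $R_{\ell}$. All of this holds for any
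prime $\ell\neq p$, including the divisors of $N$.

Let $\tau\in H$, and let $\mathrm{Fr}$ be a lift of a power of Frobenius that
fixes $y$. By (Z), the trace of $\tau\,\mathrm{Fr}^n$ on $R_{\ell}$ is
independent of $\ell$ for $n\geq1$. These traces form a linear recurrence
sequence with nonzero characteristic roots, so the same is true for $n=0$. If
the component of $\tau$ in $\mu_N$ is nontrivial, we may choose $\ell$ to divide
its order, because $p\nmid N$. Hence the character of $R_{\ell}$ vanishes outside
$W\times\{1\}$. It follows that the multiplicity of
$\mathrm{sign}\otimes\vartheta$ in this character is the same for all characters
$\vartheta$ of $\mu_N$. The two Euler characteristics to be compared are among
these multiplicities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_all}]
By \eqref{Eq_trace} and Proposition~\ref{Prop_special}, there is a virtual
$\ell$-adic representation of $\Gal(\overline{K}/K)$, unramified outside $N\ell$,
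whose Frobenius trace at every $\mathfrak p\nmid N\ell$ is the left-hand side of
\eqref{Eq_all}.

The same holds for the right-hand side. Indeed, $\epsilon_JG_J$ is a fixed
Laurent monomial in $q$, $\omega(-1)$ and Jacobi sums
$g(\omega^m)g(\omega^n)/g(\omega^{m+n})$. By Weil \cite{Weil52}, see also
\cite{SGA4h}, each of these is given at all $\mathfrak p\nmid N\ell$ by a Galois
character unramified outside $N\ell$.

We have shown that the two traces agree for almost all $\mathfrak p$. By
Chebotarev's theorem the two virtual characters are equal, so the traces agree
for all $\mathfrak p\nmid N\ell$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
Let $\rho_a=\frac12\sum_{\alpha>0}a_{\alpha}\alpha$, so that
$\eta_{\alpha}=\omega^{(\rho_a,\alpha^{\vee})}$. If $w_J$ is the longest element
of $W_J$, then $\lambda_J=\rho_a+w_J\rho_a$. For $i\notin J$ the root
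$\beta=w_J\alpha_i$ is positive, and
\[
(\lambda_J,\alpha_i^{\vee})=a_{\beta}+(\rho_a,\beta^{\vee}).
\]
If $J$ were resonant we would thus have $\eta_{\beta}\chi_{\beta}=1$. So only
$J=I$ occurs in \eqref{Eq_all}. For equal characters the product telescopes,
since the number of positive coroots of height $n$ is the number of $i$ with
$d_i>n$.
\end{proof}

\begin{remark}
Here is a small case involving both a prime dividing $\abs{W}$ and a degenerate
character. Take $\mathrm{A}_2$, $q=4$ and $\chi$ of order $3$. The sum runs over
the polynomials $X^3+aX^2+bX+1$, whose discriminant is $(ab+1)^2$. The seven with
$ab=0$ contribute $1$ each. The six with $ab\notin\F_2$ have exactly one root in
$\F_4$, and together contribute $3$. On the right of \eqref{Eq_all} we have
$g(\chi)=g(\chi^2)=-2$, and the three nonempty sets $J$ are resonant. They
contribute $6+6-2=10$, as required.
\end{remark}

Let $\mathbf G$ be the split simply connected group with root system $\Phi$.
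For classical groups the following numbers are known, see \cite{FG13} and the
references there. Theorem~\ref{Thm_all} gives one formula for all types.

\begin{corollary}\label{Cor_rs}
For $q$ odd, the number of regular semisimple conjugacy classes of
$\mathbf G(\F_q)$ is
\[
\sum_J(-1)^{\abs{J}}(q-1)^{r-\abs{J}}q^{o(J)}.
\]
The sum is over those $J\subseteq I$ for which
$\frac12\sum_{\alpha\in\Phi_J^+}\alpha$ lies in $P$, and $o(J)$ is the number of
odd degrees of $W_J$.
\end{corollary}

\begin{proof}
By Steinberg's parametrisation \cite{Steinberg68}, the number in question is
$n=\abs{W}^{-1}\sum_w\abs{T_w\cap U}$. Take every $\chi_{\alpha}$ to be the
quadratic character $\phi$, and let
$\delta=\prod_{\alpha>0}(\eup^{\alpha/2}-\eup^{-\alpha/2})$. On $T_w\cap U$ we
have $\delta^q=\det(w)\delta$, and hence $\phi(\delta^2)=\det(w)$. Therefore
$\CT_qD^{\chi}=(-1)^r\phi(-1)^{\abs{\Phi^+}}n$.

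The resonant sets are those in the statement. Moreover $g(\phi)^2=\phi(-1)q$, and
the number of even degrees of $W_J$ has the parity of $\abs{\Phi_J^+}$. This
gives $\epsilon_JG_J=\phi(-1)^{\abs{\Phi^+}}q^{o(J)}$, and the claim follows from
\eqref{Eq_all}.
\end{proof}

For $\mathrm{A}_2$, $\mathrm{C}_2$ and $\mathrm{G}_2$ one obtains $q^2-q+1$,
$q^2-3q+3$ and $q^2-2q+2$.

\section{The field of complex numbers}\label{Sec_complex}

To prove Theorem~\ref{Thm_complex} we rotate a contour, in the manner of
Dotsenko--Fateev \cite{DF85} and Kawai--Lewellen--Tye \cite{KLT86}. On a torus
the resulting phases add up to the Poincar\'e series of the affine Weyl group.

Normalise Lebesgue measure on $E$ so that $E/Q^{\vee}$ has volume $1$, and let
\[
\Delta(\theta)=\prod_{\alpha>0}\abs{2\sin\pi(\alpha,\theta)}^{2k_{\alpha}}.
\]
By \cite{Opdam89} and analytic continuation, for $\Re k_{\alpha}$ close to $0$,
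\begin{equation}\label{Eq_Opdam}
M(k):=\int_{E/Q^{\vee}}\Delta(\theta)\,\dup\theta
=\prod_{\alpha>0}
\frac{\Gamma(1+h_{\alpha}+k_{\alpha})\,\Gamma(1+h_{\alpha}-k_{\alpha})}
{\Gamma(1+h_{\alpha})^2}.
\end{equation}
For generic $u,v\in E$ let $n_{\alpha}(u,v)$ be the number of integers between
$(\alpha,u)$ and $(\alpha,v)$, and put
$n_k(u,v)=\sum_{\alpha>0}k_{\alpha}n_{\alpha}(u,v)$. Macdonald's multiparameter
form of Bott's formula \cite[Section 3]{Macdonald72} states that, for
$\Im k_{\alpha}>0$,
\begin{equation}\label{Eq_Bott}
B(k):=\sum_{w\in Q^{\vee}\rtimes W}\eup^{2\pi\iup\,n_k(u,wu)}
=\sideset{}{'}\prod_{\alpha>0}
\frac{\big(1-\eup^{2\pi\iup(h_{\alpha}+k_{\alpha})}\big)
\big(1-\eup^{2\pi\iup(h_{\alpha}-k_{\alpha})}\big)}
{\big(1-\eup^{2\pi\iup h_{\alpha}}\big)^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thm_complex}]
Use the coordinates $(\theta,\xi)$ of Section~\ref{Sec_alcove}, and let $E^+$ be
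the open dominant chamber. By $W$-symmetry, the left-hand side of
\eqref{Eq_complex} is $(4\pi)^r\abs{W}\,\Theta(1)$, where
\[
\Theta(z)=z^r\int_{E^+}\int_{E/Q^{\vee}}A_z(\theta,\xi)\,\dup\theta\,\dup\xi
\]
and
\[
A_z(\theta,\xi)=\prod_{\alpha>0}\eup^{4\pi k_{\alpha}z(\alpha,\xi)}
\big(1-\eup^{-2\pi(\alpha,z\xi+\iup\theta)}\big)^{2k_{\alpha}}
\big(1-\eup^{-2\pi(\alpha,z\xi-\iup\theta)}\big)^{2k_{\alpha}}.
\]
For $\Re z>0$ the complex powers are given by the binomial series, as in
\cite{CLWZ13}, and for $\Re z=0$ by their boundary values.

We have $\abs{1-s\eup^{\iup\varphi}}\geq\frac12\abs{1-\eup^{\iup\varphi}}$ for
$0\leq s\leq1$. If the $\Re k_{\alpha}$ are close enough to $0$, H\"older's
inequality therefore bounds the product of the binomial factors in
$L^2(E/Q^{\vee})$, uniformly in $\xi$ and in $\Re z\geq0$. In particular
$\Theta(1)$ converges and is holomorphic in $k$, so we may assume that all
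$\Im k_{\alpha}>0$. Then $\Re(k_{\alpha}z)<0$ for $0\leq\arg z\leq\pi/2$, and the
remaining factor decays exponentially in $\xi$. By uniform integrability,
$\Theta$ is continuous on this punctured closed quadrant and holomorphic in its
interior. It is invariant under multiplication of $z$ by positive reals, and
hence constant. Thus $\Theta(1)=\Theta(\iup)$.

For real $s\notin\Z$,
\[
1-\eup^{-2\pi\iup s}
=\abs{2\sin\pi s}\,\eup^{\pi\iup(\frac12-s+\lfloor s\rfloor)},
\]
and the argument displayed is the principal one. Using this with
$s=(\alpha,\xi\pm\theta)$, we get
\[
A_{\iup}(\theta,\xi)=\Delta(\theta-\xi)\,\Delta(\theta+\xi)\,
\eup^{2\pi\iup\,n_k(\theta-\xi,\theta+\xi)}
\]
almost everywhere. The right-hand side is $W$-invariant, so the factor
$\abs{W}$ extends the integration from $E^+$ to $E$. Substituting $u=\theta-\xi$
and $v=\theta+\xi$, the left-hand side of \eqref{Eq_complex} becomes
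\[
(2\pi\iup)^r\int_{E/Q^{\vee}}\int_E\Delta(u)\Delta(v)\,
\eup^{2\pi\iup\,n_k(u,v)}\,\dup v\,\dup u.
\]
The phase depends only on the alcoves containing $u$ and $v$, and $\Delta$ has
integral $M(k)/\abs{W}$ over each alcove. The last expression is therefore
\[
\frac{(2\pi\iup)^r}{\abs{W}}\,M(k)^2B(k).
\]
Now insert \eqref{Eq_Opdam} and \eqref{Eq_Bott}, and use the reflection formula
in the form
\[
\Gamma(1+s)^2\big(1-\eup^{2\pi\iup s}\big)=2\pi\iup\,\eup^{\pi\iup s}\gamma(s).
\]
The exponentials cancel. So do the powers of $2\pi\iup$, since the denominator
has $r$ more factors than the numerator. What remains is the right-hand side of
\eqref{Eq_complex}.
\end{proof}

\section{Other fields}\label{Sec_other}

Formula \eqref{Eq_Opdam} and Theorems~\ref{Thm_main} and~\ref{Thm_complex} show
that the same product of gamma factors occurs over $\mathbb R$, $\F_q$ and
$\Complex$. It is natural to expect it over non-archimedean local fields as
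well. For the Selberg integral such an analogue was proved by Fu and Zhu
\cite{FZ19}, who use Anderson's method. Our argument does not reach this case,
because we have no interpretation of the $p$-adic integral as a trace on a
one-dimensional space. We leave the $p$-adic identity for the exceptional root
systems as an open problem.

\end{document}
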